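\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
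\newcommand{\dist}{\operatorname{dist}}

\title[Fractal uncertainty for generic dilations]
{The fractal uncertainty principle for generic dilations of Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every discrete Cantor set satisfies a fractal uncertainty principle,
but the gain over the trivial exponent cannot be bounded below in terms
of the dimension $\delta$. Dyatlov conjectured that such a bound does
hold once the Fourier transform is dilated by a generic factor. We
prove this conjecture for every base and every alphabet. Any exponent
below $\max\{\frac12-\frac34\delta,\frac1{200}(1-\delta)^4\}$ is valid
on an open set of dilations of full measure. It follows that open
quantum baker's maps have a spectral gap depending only on $\delta$ for
a set of matrix sizes of density one. For closed sets invariant under
two multiplicatively independent integers, we obtain the same exponents
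at every scale and for every nondegenerate phase.
\end{abstract}

\maketitle

\section{Introduction}

A fractal uncertainty principle says that a function and its Fourier
transform cannot both be concentrated near fractal sets. For compact
sets $X_1,X_2\subset\R$, it is an estimate of the form
\begin{equation}\label{eq:fup}
 \|\one_{X_1(h)}\cF_h\one_{X_2(h)}\|_{L^2(\R)\to L^2(\R)}\le Ch^\beta
 \qquad(h\to0),
\end{equation}
where $X(h)=X+[-h,h]$ and
$\cF_hf(x)=(2\pi h)^{-1/2}\int e^{-ixy/h}f(y)\,dy$.
If the sets are Ahlfors regular of dimensions $\delta_1,\delta_2$,
then unitarity and a volume bound give the trivial exponent
$\max\{0,\frac12(1-\delta_1-\delta_2)\}$. Dyatlov and Zahl \cite{DZ}
showed that an improvement of this exponent yields an improved spectral
gap for convex co-compact hyperbolic manifolds. Estimates of this kind
have since become a basic tool in quantum chaos (see \cite{DJfull} and
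the survey \cite{Dy}).

For regular sets of dimensions in $(0,1)$, the trivial exponent can
always be improved. Bourgain and Dyatlov \cite{BDgap} proved that
\eqref{eq:fup} holds with some $\beta>0$, and Jin and Zhang \cite{JZ}
made their exponent explicit. Dyatlov and Jin \cite{DJdolg} improved on
the volume bound. In all of these results the gain depends on the
regularity constants and tends to zero as those constants grow. This
matters in applications, because the exponent is the size of the gap.
A gain depending on the dimension alone was obtained in \cite{BDdim}
for limit sets of Schottky groups. It uses the nonlinearity of the
group action, and gives a positive exponent only for dimensions below,
or slightly above, $1/2$.

The dependence on the set is best understood for discrete Cantor sets,
which were introduced in this context by Dyatlov and Jin \cite{DJopen}
to study open quantum baker's maps. We write $e(s)=e^{2\pi is}$.

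\begin{definition}\label{def:cantor}
An \emph{alphabet} in base $M\ge3$ is a set
$\cA\subset\{0,\dots,M-1\}$ with $2\le|\cA|\le M-1$. Its
\emph{dimension} is $\delta=\log|\cA|/\log M\in(0,1)$. For $k\ge0$,
$N=M^k$ and $\alpha>0$, put
\[
 \cC_k=\Bigl\{\sum_{i=0}^{k-1}a_iM^i:a_i\in\cA\Bigr\},\qquad
 \cF_{N,\alpha}u(j)=\frac1{\sqrt N}\sum_{l=0}^{N-1}
 e\Bigl(-\frac{\alpha jl}N\Bigr)u(l),
\]
and $r_k(\alpha)=\|\one_{\cC_k}\cF_{N,\alpha}\one_{\cC_k}\|_{\ell^2\to\ell^2}$.
\end{definition}

For $\alpha=1$ one has $r_k(1)=O(N^{-\beta})$ for some
$\beta>\max\{0,\frac12-\delta\}$ \cite{DJopen}. However, there are
alphabets in large bases for which the gain is arbitrarily small. They
were found in \cite{DJopen} for $\delta\le1/2$ and by Kangabire
\cite{Ka} for $\delta>1/2$. These examples exploit the exact match
between the scale $N$ and the base. Dyatlov therefore conjectured
\cite[Section~4]{Dy} that there is an exponent
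\[
 \beta>\max\{0,\tfrac12-\delta\}\quad\text{depending only on }\delta
\]
such that, for every base and every alphabet of dimension $\delta$,
the bound $r_k(\alpha)=O(N^{-\beta})$ holds for generic
$\alpha\in[1,M]$.

Kangabire \cite{Ka} obtained a nearly optimal exponent under a
Diophantine condition on $\alpha$, for a particular family of alphabets
with $\delta\le1/2$. Eswarathasan and Han \cite{EH} kept $\alpha=1$ and
chose the alphabet at random, obtaining exponents close to
$\frac12-\frac34\delta$ for $\delta<2/3$. As far as we know, no
positive exponent depending only on $\delta$ was available for general
alphabets with $\delta\ge2/3$, under any genericity assumption on
$\alpha$.

We prove the conjecture, with ``generic'' understood in the metric and
the topological sense at once. For $\delta_1,\delta_2\in[0,1)$, set
\begin{equation}\label{eq:betastar}
 \beta_*(\delta_1,\delta_2)=\max\Bigl\{
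 \frac{1-\delta_1-\delta_2}2+\frac{\min\{\delta_1,\delta_2\}}4,\
 \frac{(1-\delta_1)^2(1-\delta_2)^2}{200}\Bigr\}.
\end{equation}
Then $\beta_*(\delta,\delta)
=\max\{\frac12-\frac34\delta,\frac1{200}(1-\delta)^4\}$, which is
strictly larger than $\max\{0,\frac12-\delta\}$ for every
$\delta\in(0,1)$.

\begin{theorem}\label{thm:main}
Let $\cA$ be an alphabet of dimension $\delta$ in base $M$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\alpha>0$ the limit
\[
 \beta(\alpha)=-\lim_{k\to\infty}\frac{\log r_k(\alpha)}{k\log M}
\]
exists, and it is a lower semicontinuous function of $\alpha$.
\item Let $\beta<\beta_*(\delta,\delta)$. The set
$U_\beta=\{\alpha>0:\beta(\alpha)>\beta\}$ is open, and its complement
meets each compact subinterval of $(0,\infty)$ in a set of upper box
dimension less than $1$. Moreover, $r_k(\alpha)=O(N^{-\beta})$
uniformly on compact subsets of $U_\beta$.
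\end{enumerate}
In particular, $\beta(\alpha)\ge\beta_*(\delta,\delta)$ for almost
every $\alpha>0$.
\end{theorem}

The dilation parameter appears naturally for the open quantum baker's
map $B_N$ when the matrix size $N$ is not a power of $M$ (see
Section~\ref{sec:prelim} for the definition). Our estimates and the
localization of eigenvectors proved in \cite{DJdolg} give the following
consequence.

\begin{corollary}\label{cor:baker}
Fix an alphabet of dimension $\delta$ in base $M$, and let
$0<\beta<\beta_*(\delta,\delta)$. There is $c>0$ such that the spectral
radius of $B_N$ is at most $M^{-\beta}$ for all but $O(R^{1-c})$ of the
integers $N\in M\N$ with $N\le R$.
\end{corollary}

If the two sets are built in unrelated bases, no genericity assumption
is needed. Call a nonempty closed set $X\subset[0,1]$
\emph{$M$-invariant} if its image in $\T=\R/\Z$ is mapped into itself
by multiplication by $M$. For a real function $\Phi$ that is smooth
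near $[0,1]^2$, write
\[
 \cF_h^\Phi f(x)=(2\pi h)^{-1/2}\int e^{i\Phi(x,y)/h}f(y)\,dy .
\]

\begin{theorem}\label{thm:independent}
Let $M_1,M_2\ge2$ be integers with
$\log M_1/\log M_2\notin\mathbb Q$. For $i=1,2$, let $X_i$ be an
$M_i$-invariant set of Hausdorff dimension $\delta_i<1$. Suppose that
$\partial_x\partial_y\Phi\ne0$ on $[0,1]^2$. Then for every
$\beta<\beta_*(\delta_1,\delta_2)$,
\[
 \|\one_{X_1(h)}\cF_h^\Phi\one_{X_2(h)}\|_{L^2(\R)\to L^2(\R)}
 =O(h^\beta)\qquad(h\to0).
\]
\end{theorem}

All three results reduce to decay estimates for the norm $t(\lambda)$
of the operator
\[
 f\longmapsto\int e(\lambda xy)f(y)\,d\mu_2(y),\qquad
 L^2(\mu_2)\to L^2(\mu_1),
\]
where $\mu_1,\mu_2$ are the natural measures on two Cantor sets in
bases $M_1,M_2$.

Our starting point is the method by which Yao \cite{Yao} proved strong
Banach property~$(T)$ for $\mathrm{SL}_3(\R)$. It transfers to the real
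field the fast Fourier transform argument of Lafforgue \cite{La}. Yao
expands $x$ and $y$ in a large base and splits $xy$ into three parts.
One part produces a product of small Fourier transforms. A second is
inserted between these transforms as a sequence of isometries. The last
has bounded projective tensor norm per step, and so costs only a
constant per step as a Schur multiplier. In \cite{Yao} the isometries
are translations of Banach-valued functions. Here they are the twiddle
factors $e(\alpha n)$, $n\in\Z$, which equal $1$ when $\alpha=1$ and
are out of control for other $\alpha$. The same splitting gives
\begin{equation}\label{eq:intro-sub}
 t(\lambda)\le e^{6\pi\lambda M_1^{-k}M_2^{-l}}\,
 t(\lambda M_1^{-k})\,t(\lambda M_2^{-l}).
\end{equation}
This replaces the exact submultiplicativity of $r_k(1)$ found in
\cite{DJopen}. As in \cite{Yao}, we then pass from the bilinear phase
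to curved ones. Our version of that step loses nothing in the exponent,
and is organized like the butterfly algorithm of \cite{CDY}.

By \eqref{eq:intro-sub}, a good estimate at one large scale propagates
to all larger scales. In \cite{Yao} the estimate at one scale comes
from the type of the Banach space. We need a different source, and this
is the main new step. A standard fourth moment computation gives the
first term in \eqref{eq:betastar}, but it gives nothing when
$\delta_1=\delta_2\ge2/3$. For large dimensions we discard all but the
finest digits of the second Cantor set. This makes the set periodic,
and bounds $t(\lambda)$ by the largest number of points that a
progression $x+\theta\Z$ can have in a very thin neighborhood of the
first Cantor set (Lemma~\ref{lem:periodic}). We then show that, for
most $\theta$, this number is small for \emph{every} starting point $x$
(Lemma~\ref{lem:progression}). The reason is that a progression with
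many points contains a few additively independent ones, and these
impose an unlikely condition on each block of digits of $\theta$.

When the bases are independent, iterating \eqref{eq:intro-sub} samples
the dilation parameter along an irrational rotation, so that only its
typical values matter. Nazarov, Peres and Shmerkin \cite{NPS} used a
submultiplicative cocycle over a rotation in the same way to study
convolutions of Cantor measures.

Section~\ref{sec:prelim} collects facts about Schur multipliers and
reduces the three results to estimates for $t(\lambda)$.
Section~\ref{sec:factor} proves the factorization and treats curved
phases. Section~\ref{sec:most} establishes decay for most frequencies,
and Section~\ref{sec:proofs} combines these ingredients.

\section{Preliminaries}\label{sec:prelim}

For $i=1,2$, fix an alphabet $\cA_i$ of dimension $\delta_i$ in base
$M_i$, and put $\kappa_i=1-\delta_i$. Let
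\[
 X_i=\Bigl\{\sum_{n\ge1}a_nM_i^{-n}:a_n\in\cA_i\Bigr\}\subset[0,1],
\]
and let $\mu_i$ be the law of this sum when the digits are independent
and uniform in $\cA_i$. Unless stated otherwise, constants may depend
on the bases, the alphabets and the phase. We have
$M_iX_i\subset X_i+\Z$ and, for $0<s\le1$,
\begin{equation}\label{eq:regular}
 \mu_i([x-s,x+s])\le Cs^{\delta_i}\ \ (x\in\R),\qquad
 \mu_i([x-s,x+s])\ge C^{-1}s^{\delta_i}\ \ (x\in X_i).
\end{equation}

A \emph{cylinder} of $X_i$ of generation $k$ is an interval
$I=M_i^{-k}[j,j+1]$, where $j$ belongs to the set $\cC_k$ of the
alphabet $\cA_i$. We denote its left endpoint by $x_I$, or by $y_I$
when $i=2$. The normalized restriction $\mu_{i,I}$ of $\mu_i$ to $I$ is
the image of $\mu_i$ under the increasing affine bijection
$[0,1]\to I$. Cylinders of one generation have equal mass and overlap
in null sets.

Let $U,V$ be probability spaces and $\phi$ a real measurable function
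on $U\times V$. We write $\cT(\phi):L^2(V)\to L^2(U)$ for the operator
with kernel $e(\phi)$. Its norm lies in $(0,1]$. The norm does not
change if we replace $\phi$ by $-\phi$, add a function of one variable
to $\phi$, or pull $\phi$ back under measure preserving maps. With
$U=([0,1],\mu_1)$ and $V=([0,1],\mu_2)$, put
\[
 t_\Phi(\lambda)=\|\cT(\lambda\Phi)\|,\qquad
 t(\lambda)=\|\cT(\lambda xy)\|.
\]

For a function $R$ on $U\times V$, let $\|R\|_\pi$ be the infimum of
$\sum_n\|f_n\|_\infty\|g_n\|_\infty$ over all pointwise representations
$R(u,v)=\sum_nf_n(u)g_n(v)$ by bounded measurable functions. The next
lemma is the scalar form of the Schur multiplier estimate used in
\cite[Section~3.1]{Yao}.

\begin{lemma}\label{lem:schur}
If $R$ is real, then
$\|\cT(\phi+R)\|\le e^{2\pi\|R\|_\pi}\|\cT(\phi)\|$.
\end{lemma}

\begin{proof}
Multiplying a bounded kernel by $f(u)g(v)$ composes its operator with
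two multiplication operators. Hence multiplying it by $R$ increases the
operator norm by a factor of at most $\|R\|_\pi$. Apply this to each
term of $e(R)=\sum_m(2\pi iR)^m/m!$.
\end{proof}

In particular, $t$ is a positive continuous function, and
\begin{equation}\label{eq:stable}
 t(\lambda')\le e^{2\pi|\lambda-\lambda'|}\,t(\lambda).
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $\Psi$ be smooth near $[0,1]^2$. There are a constant $C$ and an
interval $\Omega$ containing $[0,1]$ in its interior such that
$\|\Psi\|_\pi\le C$ on $\Omega^2$, and
\[
 \|\Psi(\xi,\eta)-\Psi(\xi',\eta')\|_\pi
 \le C\bigl(\|\xi-\xi'\|_\infty+\|\eta-\eta'\|_\infty\bigr)
\]
for all measurable maps $\xi,\xi':U\to\Omega$ and
$\eta,\eta':V\to\Omega$.
\end{lemma}

\begin{proof}
Cut $\Psi$ off and extend it with period $3$ in both variables. On a
suitable $\Omega^2$ this gives $\Psi(x,y)=\sum c_{mn}e_m(x)e_n(y)$,
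where $e_m(x)=e(mx/3)$ and $\sum(1+|m|+|n|)|c_{mn}|<\infty$. The first
claim follows. For the second, use
\[
 e_m(\xi)e_n(\eta)-e_m(\xi')e_n(\eta')
 =\bigl(e_m(\xi)-e_m(\xi')\bigr)e_n(\eta)
 +e_m(\xi')\bigl(e_n(\eta)-e_n(\eta')\bigr).\qedhere
\]
\end{proof}

We now compare the operators of the introduction with $t$ and $t_\Phi$.

\begin{lemma}\label{lem:compare}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Suppose that both alphabets equal $\cA$, of dimension $\delta$ in
base $M$. For each cylinder $I$ of generation $k$, let
$\xi_I\in[0,1]$ satisfy $|\xi_I-x|\le\varepsilon$ for all $x\in I$.
Then for $\lambda>0$ the norm of the matrix
$(e(\lambda\xi_I\xi_J))_{I,J}$ is within a factor
$e^{4\pi\lambda\varepsilon}$ of $M^{\delta k}t(\lambda)$. In
particular,
\begin{equation}\label{eq:rk}
 e^{-4\pi\alpha}\le
 \frac{r_k(\alpha)}{M^{(\delta-1/2)k}\,t(\alpha M^k)}
 \le e^{4\pi\alpha}.
\end{equation}
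\item For all small $h>0$,
\[
 \|\one_{X_1(h)}\cF_h^\Phi\one_{X_2(h)}\|
 \le Ch^{(1-\delta_1-\delta_2)/2}\,t_\Phi\bigl((2\pi h)^{-1}\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\xi$ be the step function equal to $\xi_I$ on $I$. Each
cylinder has mass $M^{-\delta k}$, so the matrix has norm
$M^{\delta k}\|\cT(\lambda\xi(x)\xi(y))\|$. Since
\[
 \xi(x)\xi(y)-xy=(\xi(x)-x)\xi(y)+x(\xi(y)-y)
\]
has projective norm at most $2\varepsilon$, Lemma~\ref{lem:schur} gives
the claim. For \eqref{eq:rk}, take $\xi_I=x_I$, $\varepsilon=M^{-k}$
and $\lambda=\alpha M^k$.

(2) Put $\lambda=(2\pi h)^{-1}$. Let $\mu_i^h$ be the law of $x+hs$,
where $x$ has law $\mu_i$ and $s$ is independent and uniform in
$[-2,2]$. By \eqref{eq:regular}, the density of $\mu_i^h$ is at least
$C^{-1}h^{\delta_i-1}$ on $X_i(h)$. The left side is therefore at most
\[
 Ch^{-1/2}h^{(1-\delta_1)/2}h^{(1-\delta_2)/2}
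 \|\cT(\lambda\Phi)\|_{L^2(\mu_2^h)\to L^2(\mu_1^h)}.
\]
The last factor is the norm of $\cT(\lambda\Phi(x+hs,y+hs'))$, acting
from the variables $(y,s')$ to the variables $(x,s)$. By
Lemma~\ref{lem:smooth}, this phase differs from $\lambda\Phi(x,y)$ by a
function of projective norm $O(\lambda h)=O(1)$. Now apply
Lemma~\ref{lem:schur}.
\end{proof}

Finally we recall the open quantum baker's map of \cite{DJopen,DJdolg}.
Fix an alphabet $\cA$ in base $M$, with Cantor set $X$, and a cutoff
$\chi\in C_c^\infty((0,1);[0,1])$. Write $\cF_n=\cF_{n,1}$ for the
unitary Fourier transform on $\Z/n\Z$, and $\chi_n$ for multiplication
by $j\mapsto\chi(j/n)$. For $N=Mn$, set
\[
 B_N=\cF_N^*\bigoplus_{a=0}^{M-1}\one_{\cA}(a)\,\chi_n\cF_n\chi_n .
\]
The following localization of eigenvectors is used only for
Corollary~\ref{cor:baker}.

\begin{proposition}[Dyatlov--Jin {\cite[Section~5]{DJdolg}}]\label{prop:DJ}
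Let $\beta>0$ and $\rho\in(0,1)$. There is a constant $C$ with the
following property. Let $Z\subset\Z/N\Z$ consist of the residues of the
integers within distance $CN^{1-\rho}$ of $NX$. If $N\in M\N$ is large
and $u$ is a unit eigenvector of $B_N$ whose eigenvalue has modulus at
least $M^{-\beta}$, then
\[
 \|\one_Zu\|\ge C^{-1}N^{-\beta},\qquad
 \|u-\cF_N^*\one_Z\cF_Nu\|\le CN^{-\beta-1}.
\]
\end{proposition}

\section{Factorization of oscillatory integral operators}\label{sec:factor}

\subsection{Splitting the digits}

Let $\phi$ be real and smooth near $[0,1]^2$. For a cylinder $I$ of
$X_1$ and a cylinder $J$ of $X_2$, put
\[
 t[I,J]=\|\cT(\phi)\|_{L^2(\mu_{2,J})\to L^2(\mu_{1,I})}.
\]
The next proof follows the factorization in \cite[Section~3.2]{Yao},
with two blocks of digits in each variable.

\begin{proposition}\label{prop:factor}
Let $\cI$ be the family of all cylinders of a given length $\rho_1$
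contained in $I$, and $\cJ$ the family of all cylinders of a given
length $\rho_2$ contained in $J$. Assume that both are nonempty, and
put $b=\rho_1\rho_2\|\partial_x\partial_y\phi\|_\pi$, the norm being
taken on $[0,1]^2$. Then
\[
 t[I,J]\le e^{6\pi b}\,\max_{J'\in\cJ}t[I,J']\,\max_{I'\in\cI}t[I',J].
\]
\end{proposition}

\begin{proof}
For $x\in I'\in\cI$ and $y\in J'\in\cJ$, write $\bar x=x_{I'}$ and
$\bar y=y_{J'}$. Then
\begin{equation}\label{eq:split}
 \phi(x,y)=\phi(x,\bar y)-\phi(\bar x,\bar y)+\phi(\bar x,y)+R(x,y),
 \qquad
 R(x,y)=\int_{\bar x}^x\!\int_{\bar y}^y\partial_x\partial_y\phi .
\end{equation}
Integrating a representation
$\partial_x\partial_y\phi=\sum f_n\otimes g_n$ term by term shows that
$\|R\|_\pi\le b$.

Give $\cI\times\cJ$ the uniform probability measure, and define
\[
 L^2(\mu_{2,J})\xrightarrow{\ F_1\ }L^2(\cI\times\cJ)
 \xrightarrow{\ D\ }L^2(\cI\times\cJ)
 \xrightarrow{\ F_2\ }L^2(\mu_{1,I})
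\]
by
\begin{align*}
 F_1f(I',J')&=\int e(\phi(x_{I'},y))f(y)\,d\mu_{2,J'}(y),\\
 Dg(I',J')&=e(-\phi(x_{I'},y_{J'}))\,g(I',J'),\\
 F_2g(x)&=\frac1{|\cJ|}\sum_{J'\in\cJ}e(\phi(x,y_{J'}))\,g(I',J')
 \qquad(x\in I').
\end{align*}
By \eqref{eq:split}, $F_2DF_1=\cT(\phi-R)$. The operator $D$ is
unitary, whatever the size of $\phi$. Lemma~\ref{lem:schur} therefore
gives
\[
 t[I,J]\le e^{2\pi b}\|F_1\|\|F_2\|.
\]

The operator $F_1$ is a direct sum over $J'\in\cJ$. The block with
index $J'$ has the norm of
$\cT(\phi(\bar x,y)):L^2(\mu_{2,J'})\to L^2(\mu_{1,I})$. On
$I\times J'$ the point $\bar y$ is constant. Hence, by
\eqref{eq:split}, $\phi(\bar x,y)$ differs there from $\phi-R$ by a
function of $x$ alone. Lemma~\ref{lem:schur} bounds the norm of the
block by $e^{2\pi b}t[I,J']$. In the same way, $F_2$ is a direct sum
over $I'\in\cI$ of blocks of norm at most $e^{2\pi b}t[I',J]$.
\end{proof}

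\subsection{The bilinear phase}

Substituting $x=x_I+|I|x'$ and $y=y_J+|J|y'$, and discarding functions
of one variable, we find
\begin{equation}\label{eq:rescale}
 \|\cT(\lambda xy)\|_{L^2(\mu_{2,J})\to L^2(\mu_{1,I})}
 =t(\lambda|I||J|).
\end{equation}
Proposition~\ref{prop:factor} with $\phi=\lambda xy$ and $I=J=[0,1]$
now takes the following form.

\begin{corollary}\label{cor:sub}
For all $\lambda>0$ and all integers $k,l\ge0$,
\[
 t(\lambda)\le\exp\bigl(6\pi\lambda M_1^{-k}M_2^{-l}\bigr)\,
 t(\lambda M_1^{-k})\,t(\lambda M_2^{-l}).
\]
\end{corollary}

\subsection{Curved phases}

\begin{proposition}\label{prop:curved}
Let $\gamma>0$, and suppose that $t(\lambda)\le C\lambda^{-\gamma}$ for
all $\lambda>0$. If $\partial_x\partial_y\Phi\ne0$ on $[0,1]^2$, then
$t_\Phi(\lambda)=O(\lambda^{-\gamma+\varepsilon})$ as
$\lambda\to\infty$, for every $\varepsilon>0$.
\end{proposition}

\begin{proof}
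Fix an integer $m\ge3$. Let $\lambda\ge1$, $\phi=\lambda\Phi$ and
$\Psi=\partial_x\partial_y\Phi$. For $0\le j\le m$, let $\rho_j$ be the
largest power of $1/M_1$ not exceeding $\lambda^{-j/m}$, and let
$\rho_j'$ be the largest power of $1/M_2$ not exceeding
$\lambda^{-(m-j)/m}$. For $i\le j$, put
\[
 a(i,j)=\max\{t[I,J]:|I|=\rho_i,\ |J|=\rho_j'\}.
\]
Thus $a(0,m)=t_\Phi(\lambda)$. Since $\lambda\rho_s\rho_s'\le1$ and
$\|\Psi\|_\pi<\infty$, Proposition~\ref{prop:factor} gives
$a(i,j)\le Ca(i,s)a(s,j)$ for $i\le s\le j$. Consequently,
\begin{equation}\label{eq:chain}
 t_\Phi(\lambda)\le C^m\prod_{s=0}^{m-1}a(s,s+1).
\end{equation}

Let $1\le s\le m-2$, $|I|=\rho_s$ and $|J|=\rho'_{s+1}$. Then
\[
 |I|,|J|\le\lambda^{-1/m},\qquad
 (M_1M_2)^{-1}\lambda^{1/m}\le\lambda|I||J|\le\lambda^{1/m}.
\]
Put $\Psi_0=\Psi(x_I,y_J)$. On $I\times J$, up to functions of one
variable,
\[
 \lambda\Phi(x,y)=\lambda\Psi_0xy
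 +\lambda\int_{x_I}^x\!\int_{y_J}^y(\Psi-\Psi_0).
\]
By Lemma~\ref{lem:smooth}, $\|\Psi-\Psi_0\|_\pi\le C(|I|+|J|)$ on
$I\times J$. The last term thus has projective norm at most
$C\lambda|I||J|(|I|+|J|)\le2C$. As $|\Psi_0|$ is bounded below,
Lemma~\ref{lem:schur} and \eqref{eq:rescale} yield
\[
 a(s,s+1)\le C\max_{I,J}t\bigl(\lambda|\Psi_0||I||J|\bigr)
 \le C\lambda^{-\gamma/m}.
\]
The two remaining factors in \eqref{eq:chain} are at most $1$. Hence
$t_\Phi(\lambda)\le C_m\lambda^{-\gamma(m-2)/m}$, and $m$ is arbitrary.
\end{proof}

\section{Decay at most frequencies}\label{sec:most}

Set
\[
 \gamma_*=\beta_*(\delta_1,\delta_2)+\frac{\delta_1+\delta_2-1}2
 =\max\Bigl\{\frac{\min\{\delta_1,\delta_2\}}4,\
 \frac{\delta_1+\delta_2-1}2+\frac{\kappa_1^2\kappa_2^2}{200}\Bigr\}>0.
\]
The goal of this section is the following estimate, in which $|\cdot|$
denotes Lebesgue measure.

\begin{theorem}\label{thm:most}
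For every $\gamma<\gamma_*$ there are $c\in(0,1)$ and $C>0$ such that
\[
 \bigl|\{\lambda\in[\Lambda,2\Lambda]:t(\lambda)>\lambda^{-\gamma}\}\bigr|
 \le C\Lambda^{1-c}\qquad(\Lambda\ge1).
\]
\end{theorem}

We use the convention $\widehat\mu(\xi)=\int e(-\xi x)\,d\mu(x)$. Fix a
Schwartz function $\omega\ge0$ such that $\omega\ge1$ on $[-1,1]$ and
$\widehat\omega$ is supported in $[-\frac12,\frac12]$.

\subsection{Reduction to arithmetic progressions}

For $\theta,h>0$, let
\[
 \cN(\theta,h)=\sup_{x\in\R}\#\{w\in\Z:x+w\theta\in X_1(h)\}.
\]

\begin{lemma}\label{lem:periodic}
Let $\lambda\ge1$, let $l\ge0$ be an integer, and put
$\tau=\lambda M_2^{-l}$. Then
\[
 t(\lambda)^2\le C\lambda^{1-\delta_1-\delta_2}\,
 \tau^{-\kappa_2}\,\cN(1/\tau,1/\lambda).
\]
\end{lemma}

\begin{proof}
Put $Q=M_2^l$, so that $\tau Q=\lambda$. Let $g$ be a unit vector in
$L^2(\mu_1)$ and $G(\xi)=\int e(-\xi x)g(x)\,d\mu_1(x)$. The number
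$t(\lambda)^2$ is the supremum over $g$ of
$\int|G(\lambda y)|^2\,d\mu_2(y)$.

The measure $\mu_2$ is the law of $(j+y')/Q$, where $y'$ has law
$\mu_2$ and $j$ is independent and uniform in a set of $Q^{\delta_2}$
integers of $[0,Q)$. Forgetting the digit restrictions on $j$, we
obtain
\begin{equation}\label{eq:forget}
 \int|G(\lambda y)|^2\,d\mu_2(y)\le Q^{-\delta_2}\int
 \sum_{j\in\Z}\omega(j/Q)\,|G(\tau(j+y'))|^2\,d\mu_2(y').
\end{equation}
By the Poisson summation formula, for $s\in\R$,
\[
 \Bigl|\sum_{j\in\Z}\omega(j/Q)e(-js)\Bigr|
 =Q\Bigl|\sum_{w\in\Z}\widehat\omega(Q(s+w))\Bigr|
 \le CQ\,\one_{\{\dist(s,\Z)\le1/Q\}}.
\]
Expand the square in \eqref{eq:forget} and apply this bound with
$s=\tau(x-x')$. The right side of \eqref{eq:forget} is then at most
\[
 CQ^{\kappa_2}\iint|g(x)||g(x')|\,
 \one_{\{\dist(\tau(x-x'),\Z)\le1/Q\}}\,d\mu_1(x)\,d\mu_1(x').
\]
By the Schur test, the double integral is at most
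\[
 \sup_x\mu_1\Bigl(\bigcup_{w\in\Z}
 \bigl(x+w/\tau+[-1/\lambda,1/\lambda]\bigr)\Bigr).
\]
At most $\cN(1/\tau,1/\lambda)$ of these intervals meet $X_1$, and each
has mass at most $C\lambda^{-\delta_1}$. It remains to substitute
$Q=\lambda/\tau$.
\end{proof}

\subsection{Progressions near a Cantor set}

The next lemma concerns $X_1$ only. Its point is that the exponent $D$
does not depend on the base or on the alphabet, except through
$\kappa_1$.

\begin{lemma}\label{lem:progression}
Let $a\ge1$ be an integer, let $K\ge1$, and put
\[
 r=\lceil2/\kappa_1\rceil,\qquad n=a(r+2),\qquad D=(a+1)n.
\]
For every sufficiently large integer $L$ there is a set
$E\subset[0,1]$ with $|E|\le CL^{-2a}$ such that
\[
 \cN(\theta,L^{-D})\le(2L+1)^r
 \qquad\text{for all }\theta\in[K^{-1}L^{-a},1]\setminus E.
\]
The constant $C$ is independent of $L$.
\end{lemma}

\begin{proof}
Put $V=3KL^a$. Call $v=(v_1,\dots,v_s)\in\Z^s$ \emph{independent} if
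the only solution of $\sum m_iv_i=0$ in integers with $|m_i|\le L$ is
$m=0$. Let $\mathcal V$ be the set of independent vectors in
$\Z^r\cap[-V,V]^r$.

\medskip\noindent\textbf{Step 1. A long progression contains an
independent configuration.}
Let $\theta\in[K^{-1}L^{-a},1]$, and suppose that
$\cN(\theta,L^{-D})>(2L+1)^r$. Then there are $x\in\R$ and a set
$S\subset\Z$ with $|S|>(2L+1)^r$ and $x+\theta S\subset X_1(L^{-D})$.
After translating, we may assume that $0\in S$. Since
$X_1(L^{-D})\subset[-1,2]$, we have $S\subset[-V,V]$.

Choose $v_1,\dots,v_r\in S$ one at a time. Suppose that
$(v_1,\dots,v_{s-1})$ is independent. An integer $v_s$ destroys
independence only if $m_sv_s=-\sum_{i<s}m_iv_i$ for some
$1\le m_s\le L$ and $|m_i|\le L$. This excludes at most
$L(2L+1)^{s-1}<|S|$ values, so the choice can be continued. We obtain
$v\in\mathcal V$ with
\begin{equation}\label{eq:witness}
 x+v_i\theta\in X_1(L^{-D})\qquad(1\le i\le r).
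\end{equation}

\medskip\noindent\textbf{Step 2. One block of digits.}
Fix $v\in\mathcal V$. Let $G_v$ be the set of $\theta\in\T$ for which
there is $z\in\T$ with
\[
 \dist(z+v_i\theta,X_1+\Z)\le1/L\qquad(1\le i\le r).
\]
Let $q$ be the least integer with $M_1^q\ge LV$. Let $G_v^*$ be the
union of those arcs $M_1^{-q}[j,j+1)$ that meet $G_v$. We claim that
\begin{equation}\label{eq:block}
 |G_v^*|\le C/L.
\end{equation}

The $3/L$-neighborhood of $X_1$ in $\T$ is covered by at most
$CL^{\delta_1}$ arcs of length $1/L$. The function
$(\sin\pi Ls/(L\sin\pi s))^2$ is a nonnegative trigonometric polynomial
of degree less than $L$. It has mean $1/L$ and is at least $4/\pi^2$
for $|s|\le1/(2L)$. Summing translates of it, we get a trigonometric
polynomial $p\ge0$ of degree less than $L$ such that $p\ge1$ on this
neighborhood and $\widehat p(0)\le CL^{-\kappa_1}$. Since $v$ is
independent, expanding in Fourier series gives, for every $z\in\T$,
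\[
 \int_\T\prod_{i=1}^rp(z+v_i\theta)\,d\theta=\widehat p(0)^r
 \le CL^{-\kappa_1r}\le CL^{-2}.
\]
Now let $\theta\in G_v^*$. It is within $1/(LV)$ of a point of $G_v$,
and we may round the corresponding $z$ to a multiple of $1/L$. Hence
there is $z\in L^{-1}\Z/\Z$ such that every $z+v_i\theta$ is within
$3/L$ of $X_1+\Z$. It follows that
\[
 \one_{G_v^*}(\theta)\le\sum_{z\in L^{-1}\Z/\Z}\
 \prod_{i=1}^rp(z+v_i\theta).
\]
Integration proves \eqref{eq:block}.

\medskip\noindent\textbf{Step 3. Many blocks.}
Define
\[
 E_v=\{\theta\in[0,1]:M_1^{jq}\theta\bmod1\in G_v^*
 \text{ for }0\le j<n\},\qquad E=\bigcup_{v\in\mathcal V}E_v.
\]
The $n$ conditions defining $E_v$ depend on disjoint blocks of digits
of $\theta$ in base $M_1$. They are therefore independent, and
\eqref{eq:block} gives $|E_v|\le CL^{-n}$. Since
$|\mathcal V|\le CL^{ar}$, we obtain $|E|\le CL^{ar-n}=CL^{-2a}$.

It remains to see that \eqref{eq:witness} forces $\theta\in E_v$. We
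have $M_1^q\le M_1LV\le CL^{a+1}$. Thus for $0\le j<n$ and large $L$,
\[
 M_1^{jq}L^{-D}\le CL^{(a+1)(n-1)-D}=CL^{-a-1}\le1/L .
\]
Multiply \eqref{eq:witness} by $M_1^{jq}$ and use
$M_1X_1\subset X_1+\Z$. This shows that
$M_1^{jq}\theta\bmod1\in G_v\subset G_v^*$, with $z=M_1^{jq}x$. Hence
$\theta\in E_v$, and Step~1 completes the proof.
\end{proof}

\subsection{The exceptional frequencies}

\begin{proof}[Proof of Theorem~\ref{thm:most}]
It suffices to consider large $\Lambda$. We treat the two terms in the
definition of $\gamma_*$ separately.

\medskip\noindent\textbf{Case 1.}
Suppose that $\gamma<\frac12(\delta_1+\delta_2-1)
+\frac1{200}\kappa_1^2\kappa_2^2$.
Apply Lemma~\ref{lem:progression} with $a=\lceil2r/\kappa_2\rceil$,
$K=2M_2$ and $L=\lfloor\Lambda^{1/D}\rfloor$. Choose $l\ge0$ with
$L^a\le\Lambda M_2^{-l}<M_2L^a$. For $\lambda\in[\Lambda,2\Lambda]$,
put $\tau=\lambda M_2^{-l}$ and $\theta=1/\tau$. Then
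\[
 L^a\le\tau\le KL^a,\qquad 1/\lambda\le L^{-D},\qquad
 |d\lambda/d\theta|=\lambda\tau\le2K\Lambda L^a.
\]
The set of $\lambda\in[\Lambda,2\Lambda]$ with $\theta\in E$ therefore
has measure at most $C\Lambda L^{-a}\le C\Lambda^{1-a/D}$. For every
other $\lambda$ in this interval, Lemmas~\ref{lem:periodic} and
\ref{lem:progression} give
\begin{equation}\label{eq:gain}
 \lambda^{\delta_1+\delta_2-1}t(\lambda)^2
 \le CL^{-a\kappa_2+r}\le CL^{-a\kappa_2/2}
 \le C\lambda^{-a\kappa_2/(2D)}.
\end{equation}

To evaluate the exponent, note that $3\le r\le3/\kappa_1$. Hence
\[
 6\le a\le\frac{2r+1}{\kappa_2}\le\frac7{\kappa_1\kappa_2},\qquad
 r+2\le\frac5{\kappa_1},\qquad n\le\frac{35}{\kappa_1^2\kappa_2},
\]
and so
\[
 \frac{a\kappa_2}{4D}=\frac a{a+1}\cdot\frac{\kappa_2}{4n}
 \ge\frac67\cdot\frac{\kappa_1^2\kappa_2^2}{140}
 >\frac{\kappa_1^2\kappa_2^2}{200}.
\]
Thus \eqref{eq:gain} implies $t(\lambda)\le\lambda^{-\gamma}$ once
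$\Lambda$ is large.

\medskip\noindent\textbf{Case 2.}
Suppose that $4\gamma<\min\{\delta_1,\delta_2\}$, and choose $d>0$ with
$4\gamma<d<\min\{\delta_1,\delta_2\}$. Bounding the norm of
$\cT(\lambda xy)\cT(\lambda xy)^*$ by its Hilbert--Schmidt norm gives
\[
 t(\lambda)^4\le\iint|\widehat\mu_2(\lambda(x-x'))|^2
 \,d\mu_1(x)\,d\mu_1(x').
\]
For $R\ge1$, \eqref{eq:regular} gives
\[
 \int_{-R}^R|\widehat\mu_2(\xi)|^2\,d\xi
 \le R\iint|\widehat\omega(R(y-y'))|\,d\mu_2(y)\,d\mu_2(y')
 \le CR^{1-\delta_2}.
\]
Together with $|\widehat\mu_2|\le1$, this shows that for $s\ne0$,
\[
 \frac1\Lambda\int_\Lambda^{2\Lambda}
 |\widehat\mu_2(\lambda s)|^2\,d\lambda
 \le C\min\{1,(\Lambda|s|)^{-\delta_2}\}\le C(\Lambda|s|)^{-d}.
\]
Since $d<\delta_1$, the function $|x-x'|^{-d}$ is integrable for
$\mu_1\times\mu_1$. Hence
$\int_\Lambda^{2\Lambda}t(\lambda)^4\,d\lambda\le C\Lambda^{1-d}$. By
Chebyshev's inequality, the set in the statement has measure at most
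$C\Lambda^{1+4\gamma-d}$.
\end{proof}

\section{Fractal uncertainty principles}\label{sec:proofs}

In the first two proofs both alphabets equal $\cA$, so that
$\gamma_*=\beta_*(\delta,\delta)+\delta-\frac12$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $f_k(\alpha)=\log t(\alpha M^k)+6\pi\alpha$. This is a continuous
function of $\alpha$, and it is at most $6\pi\alpha$.
Corollary~\ref{cor:sub} with $\lambda=\alpha M^{k+l}$ states that
\begin{equation}\label{eq:subadd}
 f_{k+l}(\alpha)\le f_k(\alpha)+f_l(\alpha).
\end{equation}
By Fekete's lemma and \eqref{eq:rk}, the limit $\beta(\alpha)$ exists
and
\begin{equation}\label{eq:sup}
 \beta(\alpha)=\frac12-\delta+\sup_{k\ge1}\frac{-f_k(\alpha)}{k\log M}.
\end{equation}
It is finite, because a single column of the matrix shows that
$r_k(\alpha)\ge N^{(\delta-1)/2}$. A supremum of continuous functions
is lower semicontinuous. This proves (i) and shows that $U_\beta$ is
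open.

Let $\beta<\beta_*(\delta,\delta)$ and
$\gamma=\beta+\delta-\frac12<\gamma_*$. If $\alpha_0\in U_\beta$, then
by \eqref{eq:sup} there is $k_0$ such that
$f_{k_0}(\alpha)<-\gamma k_0\log M$ for all $\alpha$ near $\alpha_0$.
Write $k=qk_0+j$ with $0\le j<k_0$. For these $\alpha$,
\eqref{eq:subadd} gives
\[
 f_k(\alpha)\le qf_{k_0}(\alpha)+6\pi\alpha\le-\gamma k\log M+C.
\]
By \eqref{eq:rk}, $r_k(\alpha)=O(N^{-\beta})$ uniformly near
$\alpha_0$, and hence uniformly on compact subsets of $U_\beta$.

Next let $P$ be the part of the complement of $U_\beta$ in a compact
interval $[a,b]\subset(0,\infty)$. By \eqref{eq:sup}, every
$\alpha\in P$ satisfies $t(\alpha M^k)\ge e^{-6\pi b}M^{-\gamma k}$ for
\emph{all} $k\ge1$. Choose $\gamma'\in(\gamma,\gamma_*)$. If $k$ is
large and $\dist(\alpha',P)\le M^{-k}$, then \eqref{eq:stable} gives
\[
 t(\alpha'M^k)\ge e^{-2\pi-6\pi b}M^{-\gamma k}>(\alpha'M^k)^{-\gamma'}.
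\]
The points $\alpha'M^k$ lie in a bounded number of intervals
$[\Lambda,2\Lambda]$ with $\Lambda$ comparable to $M^k$. By
Theorem~\ref{thm:most}, the $M^{-k}$-neighborhood of $P$ therefore has
measure $O(M^{-ck})$. So $P$ has upper box dimension at most $1-c$,
which proves (ii). The last assertion follows by letting $\beta$
increase to $\beta_*(\delta,\delta)$ along a sequence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:baker}]
Choose $\beta'\in(\beta,\beta_*(\delta,\delta))$ and put
$\gamma=\beta'+\delta-\frac12$. Fix $\gamma'\in(\gamma,\gamma_*)$. If
$N$ is large and $t(N)>N^{-\gamma}$, then
$t(\lambda)>\lambda^{-\gamma'}$ on $[N,N+1]$ by \eqref{eq:stable}.
Theorem~\ref{thm:most} shows that this happens for only $O(R^{1-c})$
integers $N\le R$. It is thus enough to prove the spectral bound for
large $N\in M\N$ with $t(N)\le N^{-\gamma}$.

Choose $k$ with $M^k\le N<M^{k+1}$, and let $Z_0$ be the set of the
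integers $\lfloor Nx_I\rfloor$, where $I$ runs over the cylinders of
generation $k$. These integers are distinct.
Lemma~\ref{lem:compare}(1), with $\xi_I=\lfloor Nx_I\rfloor/N$,
$\varepsilon=(M+1)/N$ and $\lambda=N$, gives
\[
 \|\one_{Z_0}\cF_N^*\one_{Z_0}\|\le CN^{\delta-1/2}t(N)\le CN^{-\beta'}.
\]
This norm is unchanged when either copy of $Z_0$ is translated in
$\Z/N\Z$. Take $\rho<1$ with $2(1-\rho)<\beta'-\beta$. The set $Z$ of
Proposition~\ref{prop:DJ} is covered by $O(N^{1-\rho})$ translates of
$Z_0$, so
\[
 \|\one_Z\cF_N^*\one_Z\|\le CN^{2(1-\rho)-\beta'}=o(N^{-\beta}).
\]
Suppose that $B_N$ had a unit eigenvector $u$ with eigenvalue of
modulus at least $M^{-\beta}$. Proposition~\ref{prop:DJ} would give
\[
 C^{-1}N^{-\beta}\le\|\one_Zu\|
 \le\|\one_Z\cF_N^*\one_Z\|+CN^{-\beta-1}=o(N^{-\beta}),
\]
which is false for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:independent}]
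We first assume that $X_1,X_2$ are the Cantor sets of
Section~\ref{sec:prelim}. By Proposition~\ref{prop:curved} and
Lemma~\ref{lem:compare}(2), it suffices to show that
$t(\lambda)=O(\lambda^{-\gamma})$ for every $\gamma\in(0,\gamma_*)$.

Let $\gamma<\gamma'<\gamma_*$. For $Q=M_1^k$, define the continuous
function
\[
 w(s)=\log t(QM_2^{-s})+6\pi,\qquad s\in[0,1].
\]
We have $w\le6\pi$ everywhere. By Theorem~\ref{thm:most}, we have
$w\le6\pi-\gamma'\log(Q/M_2)$ outside a set of measure $O(Q^{-c})$. We
may therefore fix $k$ so large that
\begin{equation}\label{eq:mean}
 \int_0^1w(s)\,ds<-\gamma\log Q.
\end{equation}

For $\lambda\ge Q$, let $l=\lceil\log_{M_2}(\lambda/Q)\rceil$ and
$s(\lambda)=l-\log_{M_2}(\lambda/Q)\in[0,1)$. Then
$\lambda M_2^{-l}=QM_2^{-s(\lambda)}$ and
$\lambda M_1^{-k}M_2^{-l}\le1$, so Corollary~\ref{cor:sub} gives
\[
 \log t(\lambda)\le\log t(\lambda/Q)+w(s(\lambda)).
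\]
Dividing $\lambda$ by $Q$ adds $\vartheta=\log_{M_2}Q$ to $s(\lambda)$
modulo $1$. Iterating $m=\lfloor\log\lambda/\log Q\rfloor$ times and
using $t\le1$, we obtain
\[
 \log t(\lambda)\le\sum_{j=0}^{m-1}w(\{s(\lambda)+j\vartheta\}),
\]
where $\{\cdot\}$ is the fractional part. The number $\vartheta$ is
irrational and $w$ is Riemann integrable. By Weyl's equidistribution
theorem, the averages $m^{-1}\sum_{j<m}w(\{s+j\vartheta\})$ converge to
$\int_0^1w$ uniformly in $s$. Thus, by \eqref{eq:mean},
\[
 \log t(\lambda)\le-\gamma m\log Q\le-\gamma\log\lambda+\gamma\log Q
\]
for all large $\lambda$. This proves the theorem for Cantor sets.

Now let $X_1,X_2$ be general invariant sets. For $k\ge1$, let
$\cA_{i,k}$ be the set of $j\in\{0,\dots,M_i^k-1\}$ such that
$M_i^{-k}[j,j+1]$ meets $X_i\cup\{0,1\}$. By invariance, every point of
$X_i$ has an expansion in base $M_i^k$ with all digits in $\cA_{i,k}$.
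So $X_i$ is contained in the Cantor set with these digits. The box
dimension of an invariant set exists and equals its Hausdorff dimension
\cite[Proposition~III.1]{Fu}. Hence
$\log|\cA_{i,k}|/\log M_i^k\to\delta_i<1$. In particular, $\cA_{i,k}$
is an alphabet for large $k$. The bases $M_1^k$ and $M_2^k$ are again
multiplicatively independent, and $\beta_*$ is continuous. For large
$k$ the estimate with exponent $\beta$ therefore holds for these two
Cantor sets, and so for their subsets $X_1,X_2$.
\end{proof}

\begin{remark}
We do not claim that the exponent \eqref{eq:betastar} is sharp. Testing
on a function supported at one point of $\cC_k$, and on the conjugate
of one row of the matrix, gives only the upper bound
$\beta(\alpha)\le\frac12(1-\delta)$. We do not know whether equality
holds for almost every $\alpha$. Nor do we know whether an exponent
depending only on $\delta$ is valid for every irrational $\alpha$.
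\end{remark}

\end{document}
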